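\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30truemm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
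\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Exact order of zeros of twisted Dedekind zeta functions]{Exact Order of Zeros of Twisted Dedekind Zeta Functions over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 11M38; Secondary: 11R42, 11R58, 20C20}


\begin{abstract}
Fix any finite field $\F_q$ and any geometric Galois extension $L/\F_q(t)$ with group $G$. Twist the irreducible Artin $L$-functions of $G$ by a Dirichlet character of prime conductor of degree $n$. Each has about $n$ times its dimension many zeros. We prove that, on average, all but $O(\log n)$ of these zeros are simple and belong to only one of the $L$-functions. Hence $100\%$ of the zeros of the twisted Dedekind zeta function of $L$ have exactly the order that the representation theory of $G$ predicts. There is no restriction on $q$, on $G$, or on the ramification.
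\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

If $L/\Q$ is a Galois extension with group $G$, then $\zeta_L(s)=\prod_\rho L(s,\rho)^{\dim\rho}$, where $\rho$ runs over the irreducible representations of $G$. This factorization is believed to explain every multiple zero off the real axis: each such zero should come from a single $\rho$ and have order exactly $\dim\rho$. The prediction has two halves. The lower bound on the order follows if no factor has a pole. The upper bound requires that the zeros of each factor be simple and that different factors have no zeros in common.

Browkin \cite{Browkin} asked whether every nonabelian $L$ has multiple zeros. Hu, Kaneko, Martin and Schildkraut \cite{HKMS} showed that it does, both directly and from a theorem of Stark \cite{Stark}. They also obtained the predicted zeros of order at least $3$, and conjectured the lower bound for all orders. Proofs of Artin's holomorphy conjecture have very recently been announced; see Liu \cite{Liu}, who builds on work of OpenAI and credits an announcement by Alp\"oge. Granting these, the conjectures of \cite{HKMS} follow, and what remains is the upper bound.

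About the upper bound little is known. The $L$-function of a holomorphic newform has infinitely many simple zeros \cite{Booker}, but we know of no such theorem for an irreducible Artin $L$-function of degree at least $3$; see \cite{Nguyen} for a conditional approach. Even over function fields, where holomorphy and the Riemann hypothesis are theorems of Weil, the upper bound is a separate problem. In this paper we prove it over function fields for $100\%$ of the zeros and for every Galois group. We prove nothing new over number fields.

Fix a power $q$ of a prime $p$ and put $K=\F_q(t)$. Let $L/K$ be a finite Galois extension with group $G$ that is \emph{geometric}, meaning that $L$ has constant field $\F_q$. We write $L$-functions in the variable $u=q^{-s}$. The function $\zeta_L$ has only finitely many zeros in $u$, and the customary substitute for moving up the critical line is to twist by a character of large conductor.

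Let $\cF_n$ be the set of nontrivial Dirichlet characters modulo primes $P\in\F_q[t]$ of degree $n$. Throughout, $n$ is large enough that these primes are unramified in $L$. For $\chi\in\cF_n$ and a subgroup $H\le G$, the twisted Dedekind zeta function of $L^H$ is
\begin{equation}\label{eq:factor}
\zeta_{L^H}(u,\chi):=L(u,\chi\circ N_{L^H/K})=\prod_\rho L(u,\rho\otimes\chi)^{\dim\rho^H}.
\end{equation}
Here $L(u,\rho\otimes\chi)$ is a polynomial of degree $n\dim\rho+O(1)$. Put
\[
\Phi(u,\chi):=\prod_\rho L(u,\rho\otimes\chi),
\]
and let $\cE(\chi)$ be the number of zeros of $\Phi(u,\chi)$, counted with multiplicity, that are not simple. Thus $\cE(\chi)$ counts both the multiple zeros of the individual factors and the zeros shared by two factors. Finally, let $e(\chi)$ be $q^n-1$ divided by the order of $\chi$.

\begin{theorem}\label{thm:main}
Let $L/\F_q(t)$ be a finite geometric Galois extension and let $B>0$. For all but $O_{L,B}(q^n/n^B)$ primes $P$ of degree $n$, every nontrivial character $\chi$ modulo $P$ satisfies
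\[
\cE(\chi)\ll_{L,B}\log\big(n\,e(\chi)\big).
\]
Moreover,
\[
\frac1{|\cF_n|}\sum_{\chi\in\cF_n}\cE(\chi)\ll_L\log n.
\]
\end{theorem}

This determines the order of almost every zero of \eqref{eq:factor}, whether or not $L^H/K$ is Galois.

\begin{theorem}\label{thm:orders}
Let $H\le G$ and $\mu\ge1$, and let $N_\mu(\chi)$ be the number of distinct zeros of $\zeta_{L^H}(u,\chi)$ of order exactly $\mu$. Then
\[
\frac1{|\cF_n|}\sum_{\chi\in\cF_n}\Big|N_\mu(\chi)-n\sum_{\dim\rho^H=\mu}\dim\rho\Big|\ll_L\log n.
\]
\end{theorem}

For $H=1$, the order of a random zero of $\zeta_L(u,\chi)$, counted with multiplicity, is therefore distributed in the limit like $\dim\rho$ under the Plancherel measure of $G$. We also obtain a converse to Artin holomorphy.

\begin{corollary}\label{cor:poles}
Let $\xi=\sum_\rho a_\rho\rho$ be a virtual representation of $G$. On average over $\chi\in\cF_n$, the number of poles of $L(u,\xi\otimes\chi)$, counted with multiplicity, is
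\[
n\sum_{a_\rho<0}|a_\rho|\dim\rho+O_{L,\xi}(\log n).
\]
In particular, if these twists have no poles for all large $n$, then $\xi$ is a true representation.
\end{corollary}

When the conductor degree is fixed and $q\to\infty$, questions of this kind are governed by monodromy, and in many families even linear independence of the zeros is known. See Chavdarov \cite{Chavdarov}, Kowalski \cite{Kowalski}, Cha, Fiorilli and Jouve \cite{CFJ}, and Perret-Gentil \cite{PG}. For fixed $q$, Bui and Florea \cite{BF} used pair correlation to show that at least $67.25\%$ of the zeros of quadratic Dirichlet $L$-functions are simple. That method weakens as the degree of the $L$-function grows. Koymans, Pagano and Shusterman \cite{KPS} treat vanishing at a prescribed point in the quadratic family. To our knowledge, Theorem~\ref{thm:main} is the first result of density one for $L$-functions of arbitrary degree over an arbitrary fixed finite field.

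The proof is algebraic. The number $\cE(\chi)$ is unchanged by Galois conjugation of $\chi$, so, in the spirit of Rohrlich \cite{Rohrlich}, we may choose a convenient conjugate. Modulo $p$, the inverse zeros become eigenvalues of a Cartier operator twisted by a polynomial $g(t)$. This link is familiar from the work of Goss \cite{Goss} and Thakur \cite{Thakur}. We choose the conjugate so that $g$ depends on boundedly many widely separated Frobenius powers of a root of $P$. These behave like the independent variables of Pellarin's $L$-series \cite{Pellarin}.

The main difficulty is to show that the resulting generic operator has no unforced multiplicity. We degenerate it until an eigenspace is a copy of the regular representation. To first order, that eigenspace splits according to an element of the group algebra, an additive analogue of the spin of a prime ideal \cite{FIMR}. We do not control this element directly. Instead we show that an auxiliary prime of bounded degree can move it to any prescribed value.

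\section{Preliminaries}\label{sec:prelim}

Implied constants may depend on $L$. We write $\Lambda$ for an algebraic closure of $\F_q$, and $\Bbbk$ for a field containing $\Lambda$. Eigenvalues are taken in an algebraic closure and counted with algebraic multiplicity. Standard facts on function fields can be found in \cite{Rosen}.

\begin{lemma}\label{lem:conj}
For a nontrivial character $\chi$ modulo $P$, the number $\cE(\chi)$ depends only on $P$ and the order of $\chi$.
\end{lemma}

\begin{proof}
The group $(\F_q[t]/P)^\times$ is cyclic, so characters of equal order are conjugate under $\Gal(\overline\Q/\Q)$. An automorphism $\sigma$ of $\overline\Q$ permutes the irreducible characters of $G$, and hence carries $\Phi(u,\chi)$ to $\Phi(u,\chi^\sigma)$.
\end{proof}

\subsection*{The Cartier operator}
Let $Y$ be a smooth projective geometrically connected curve over $\F_q$, and let $F$ be the $q$-power Frobenius on $Y(\Lambda)$. For $f\in\F_q(Y)\otimes\Lambda$, let $\tau(f)$ and $f^{(1)}$ be the results of applying the $q$-th power map to the first and to the second tensor factor, respectively. Thus $f^{(1)}(F\eta)=f(\eta)^q$. We write $f^{(i)}$ for the $i$-th iterate.

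The $(\log_pq)$-th iterate of the Cartier operator is $\F_q$-linear on the differentials of $\F_q(Y)$. Let $\cC$ be its $\Lambda$-\emph{linear} extension. It commutes with automorphisms of $Y$, and the usual properties of the Cartier operator \cite[\S10]{SerreTop} read
\begin{equation}\label{eq:cartier}
\cC(\tau(f)\omega)=f\,\cC\omega,\qquad
\cC\Big(\frac{df}f\Big)=\frac{df^{(1)}}{f^{(1)}},\qquad
\res_{F\eta}\cC\omega=\res_\eta\omega.
\end{equation}
Moreover, for every integer $\nu$,
\begin{equation}\label{eq:poles}
\ord_\eta\omega\ge-\nu-1\quad\Longrightarrow\quad\ord_{F\eta}\cC\omega\ge-\lfloor\nu/q\rfloor-1.
\end{equation}

From now on $Y$ is the curve of $L$. The group $G$ acts on points so that $(\sigma f)(\sigma\eta)=f(\eta)$. A point is \emph{finite} if $t$ is regular there. Let $\cW$ be the space of differentials on $Y_\Lambda$ that are regular at all finite points. For $a\ge1$, let $W_a\subset\cW$ consist of those $\omega$ for which $t^{-a}\omega$ has at most simple poles above $\infty$. By Riemann--Roch, $\dim W_a=|G|a+O(1)$. For $g\in\Bbbk[t]$, define an endomorphism of the $\Bbbk[G]$-module $\cW\otimes\Bbbk$ by
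\[
T_g\omega:=\cC(g\omega).
\]

Suppose that $\deg g\le(q-1)a$. By \eqref{eq:poles}, $T_g$ preserves $W_a\otimes\Bbbk$, and each element of $\cW\otimes\Bbbk$ is sent into $W_a\otimes\Bbbk$ by some power of $T_g$. So the generalized eigenspaces of the nonzero eigenvalues may be computed on any such $W_a$. We use this without further comment. By \eqref{eq:cartier}, for nonzero $\Pi\in\F_q[t]$ we have
\begin{equation}\label{eq:gauge}
\Pi^{-1}T_g(\Pi\omega)=\cC(g\Pi^{1-q}\omega)\qquad(\omega\in\Pi^{-1}\cW\otimes\Bbbk).
\end{equation}

\subsection*{Separating endomorphisms}
We need a condition in characteristic $p$ which forces every lift of an endomorphism to characteristic $0$ to have irreducible eigenspaces. Some care is required because $p$ may divide $|G|$.

Let $\cO$ be a complete discrete valuation ring of characteristic $0$, with residue field $\Lambda$ and uniformizer $\varpi$, that contains the $|G|$-th roots of unity. We use the following facts on finitely generated modules \cite[\S14]{SerreRep}. A projective $\Lambda[G]$-module $E$ lifts to a projective $\cO[G]$-module $\widetilde E$. Every $\cO[G]$-lattice with reduction $E$ is isomorphic to $\widetilde E$, and $\End_G(\widetilde E)$ reduces to $\End_G(E)$. Every projective $\Bbbk[G]$-module has the form $E\otimes\Bbbk$, with $E$ unique up to isomorphism.

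For $S\in\End_G(\widetilde E)$, put
\[
\phi_S(X):=\prod_\rho\det\big(X-S\mid\Hom_G(\rho,\widetilde E[1/p])\big).
\]
The coefficients of $\phi_S$ are polynomials in $S$ over $\cO$, and its roots are the eigenvalues of $S$. The discriminant $\disc\phi_S$ is a nonzero homogeneous polynomial in $S$. It is nonzero at $S$ exactly when every generalized eigenspace of $S$ is an irreducible representation of $G$.

Let $\varpi^{v(E)}$ be the content of this polynomial, and let $\delta_E$ be the reduction of $\varpi^{-v(E)}\disc\phi_S$. Then $\delta_E$ is a nonzero homogeneous polynomial on $\End_G(E)$ of degree at most $(\dim E)^2$. It is invariant under conjugation and under addition of scalars. Since $\Lambda$ is infinite, $v(E)$ is the least valuation that $\disc\phi_S$ attains.

\begin{definition}
An endomorphism $T$ of a finite-dimensional $\Bbbk[G]$-module is \emph{separating} if the module is projective, say $E\otimes\Bbbk$, and $\delta_E(T)\ne0$. An eigenvalue of an endomorphism of an arbitrary finite-dimensional $\Bbbk[G]$-module is \emph{good} if it is nonzero and the restriction to its generalized eigenspace is separating.
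\end{definition}

If $p\nmid|G|$, a nonzero eigenvalue is good exactly when its generalized eigenspace is irreducible.

\begin{lemma}\label{lem:sum}
If $T_1$ and $T_2$ have no common eigenvalue, then $T_1\oplus T_2$ is separating if and only if $T_1$ and $T_2$ are.
\end{lemma}

\begin{proof}
We have $\disc\phi_{S_1\oplus S_2}=\disc\phi_{S_1}\cdot\disc\phi_{S_2}\cdot\Res(\phi_{S_1},\phi_{S_2})^2$. So it suffices to show that $v$ is additive, that is, $v(E)=\sum_iv(E_i)$ when $E=E_1\oplus\dots\oplus E_j$ with each $E_i$ indecomposable.

Choose $S_i$ attaining $v(E_i)$, and add scalars to make their residual eigenvalues disjoint. This gives $v(E)\le\sum_iv(E_i)$. Conversely, an endomorphism of $E$ has at most $j$ distinct eigenvalues, and those with exactly $j$ form a nonempty Zariski open set. Choose $T$ in this set with $\delta_E(T)\ne0$. By Krull--Schmidt, its generalized eigenspaces are isomorphic to the $E_i$. By Hensel's lemma, a lift of $T$ decomposes accordingly. Hence $v(E)\ge\sum_iv(E_i)$.
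\end{proof}

\begin{lemma}\label{lem:perturb}
Let $W$ be a finite-dimensional $\Bbbk[G]$-module and $T=T_0+sT_1+\dotsb\in\End_G(W)[[s]]$. Let $\lambda\in\Bbbk^\times$ be an eigenvalue of $T_0$, with generalized eigenspace $E$ and spectral projection $\pr\colon W\to E$. Let $E^\sharp$ be the summand of $W[[s]]$ belonging to the eigenvalues of $T$ that reduce to $\lambda$.
\begin{enumerate}
\item[(a)] The map $\pr$ identifies $E^\sharp$ with $E[[s]]$. If $\lambda$ is good, then so are all eigenvalues of $T$ that reduce to $\lambda$.
\item[(b)] Suppose that $T_0=\lambda$ on $E$. Then $T$ acts on $E[[s]]$ as $\lambda+s\pr T_1+O(s^2)$. If $\pr T_1|_E$ is separating, then all eigenvalues of $T$ that reduce to $\lambda$ are good.
\end{enumerate}
\end{lemma}

\begin{proof}
The summand exists by Hensel's lemma, and $\pr\colon E^\sharp\to E[[s]]$ is an isomorphism because it is one modulo $s$. The formula in (b) follows from $\pr T_0=\lambda\pr$. Under the last hypothesis of (a), the restriction of $T$ to $E^\sharp$ has separating reduction. Under that of (b), the restriction of $(T-\lambda)/s$ does. In both cases $T$ is separating on $E^\sharp[1/s]$, and Lemma~\ref{lem:sum} applies.
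\end{proof}

Now let $W$ be a $\Lambda[G]$-module of dimension $d$, let $R$ be a polynomial ring over $\Lambda$, and let $T\in\End_G(W)\otimes R$. Goodness of an eigenvalue is preserved by conjugation over the fraction field of $R$. So the roots of an irreducible factor of $\det(X-T)$ are either all good or all not good.

\begin{lemma}\label{lem:specialize}
Write $\det(X-T)=\cA\cB$ with $\cA,\cB\in R[X]$ monic and without common roots.
\begin{enumerate}
\item[(a)] Suppose that no root of $\cA$ is good. Then the same holds after any specialization $R\to\Bbbk$.
\item[(b)] Suppose that $d>|G|$, and that every root of $\cB$ is good and lies outside $\Lambda$. Then there is a nonzero $D\in R$ such that, under any specialization $R\to\Lambda$ not killing $D$, every root $\lambda$ of $\cB$ is good and satisfies $\lambda^{|G|}\ne1$. If the entries of $T$ have degree at most $\kappa$ in some variable, then $D$ has degree at most $5d^4\kappa$ in that variable.
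\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let the specialization send the variables to $a_i$. Send them instead to $a_i+sb_i$, where the $b_i$ are new indeterminates. This embeds $R$ in a power series ring over an algebraically closed field. A good root of $\cA$ at $s=0$ would lift to a good root of $\cA$ by Lemma~\ref{lem:perturb}(a).

(b) Let $\Bbbk$ be the fraction field of $R$. The image of $\cA(T)$ is the direct summand $\ker\cB(T)$ of $W\otimes\Bbbk$. By Lemma~\ref{lem:sum}, $T$ is separating on it, and in particular it has the form $E\otimes\Bbbk$ with $E$ projective. So there are $G$-maps $i\colon E\to W$ and $j\colon W\to E$, defined over $\Bbbk$, such that $U:=j\cA(T)i$ is invertible. By Zariski density we may take $i$ and $j$ over $\Lambda$. Put $U':=jT\cA(T)i$. The map $\cA(T)i$ identifies $U^{-1}U'$ with the restriction of $T$ to $\ker\cB(T)$. Hence
\[
D:=\det U\cdot\Res\big(\cB,\,(X^{|G|+1}-X)\cA\big)\cdot\delta_E\big(\operatorname{adj}(U)U'\big)\ne0.
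\]
At a point where $D\ne0$, the polynomials $\cA$ and $\cB$ remain coprime and $\cA(T)i$ remains injective. By dimension it maps $E$ onto $\ker\cB(T)$, where $T$ is therefore separating. Lemma~\ref{lem:sum} gives the assertion about the roots.

With respect to the degree valuation in the given variable, every eigenvalue of $T$ has degree at most $\kappa$. So the entries of $\cA(T)$ have degree at most $d\kappa$. The three factors of $D$ then have degrees at most $d^2\kappa$, $2d^2\kappa$ and $2d^4\kappa$.
\end{proof}

\section{A Theorem of Serre}\label{sec:serre}

The following classical theorem lets us pass from the Cartier operator to characteristic $0$.

\begin{lemma}[Serre {\cite[\S11]{SerreTop}}]\label{lem:serre}
Let $Z$ be a smooth projective geometrically connected curve over $\F_q$ with Jacobian $J$. Send the class of a divisor $\Delta$ with $p\Delta=\dv f$ to $df/f$. This identifies $J[p](\Lambda)\otimes_{\F_p}\Lambda$ with the largest subspace of $H^0(Z_\Lambda,\Omega^1)$ on which the Cartier operator is bijective.
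\end{lemma}

The identification respects automorphisms of $Z$. By \eqref{eq:cartier}, it carries the Frobenius endomorphism of $J$ to $\cC$.

\begin{proposition}\label{prop:lift}
Let $\theta\in\Lambda$ be a root of a prime $P$ of degree $n$, and put $N=q^n-1$. Let
\[
g=\prod_i(\theta^{q^i}-t)^{k_i},\qquad k=\sum_ik_iq^i,
\]
where $k_i\ge0$ and $N\nmid k$. Suppose that $T_g$ has at least $|G|h$ good eigenvalues $\lambda$ with $\lambda^{|G|}\ne1$. Then every character $\chi$ modulo $P$ with $e(\chi)=\gcd(k,N)$ satisfies
\[
\cE(\chi)\le2|G|(n-h)+O(1).
\]
\end{proposition}

\begin{proof}
Let $K_P$ be the field generated by the $P$-torsion of the Carlitz module. Its Galois group over $K$ is $(\F_q[t]/P)^\times$. It is totally and tamely ramified at $P$ and unramified at the other finite primes, and its infinite places have degree $1$ \cite[Chapter~12]{Rosen}. So $LK_P/K$ is geometric with group $\Gamma=G\times(\F_q[t]/P)^\times$. Let $Z$ be its curve and $J$ the Jacobian.

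We recall the Gauss sums of Thakur \cite{Thakur}. The $P$-torsion, tensored with $\Lambda$, is isomorphic to $\Lambda[t]/P$, with $t$ acting by the Carlitz operator $t+\tau$. For each root $\theta'$ of $P$, take an eigenvector with eigenvalue $\theta'$. It is a nonzero function, regular at finite points, on which $\tau$ acts as multiplication by $\theta'-t$ and $a\in(\F_q[t]/P)^\times$ acts by $a(\theta')$. A product of these gives a nonzero function $\mathfrak g$, regular at finite points and fixed by $G$, with
\[
\tau(\mathfrak g)=g\,\mathfrak g,\qquad a\cdot\mathfrak g=a(\theta)^k\mathfrak g.
\]
At a finite point $\eta$ not above $P$, the first relation gives $q\ord_{F\eta}\mathfrak g=\ord_\eta\mathfrak g$. Frobenius orbits are finite, so $\mathfrak g$ is a unit at such points.

Let $\psi$ be the $\cO$-valued Teichm\"uller lift of $a\mapsto a(\theta)^{-k}$. It has the same order as $\chi$. By \eqref{eq:cartier}, the map $\omega\mapsto\omega/\mathfrak g$ identifies the meromorphic differentials on $Y_\Lambda$ with the $\psi$-component of those on $Z_\Lambda$, and it carries $T_g$ to $\cC$. Let $\lambda\ne0$ with $\lambda^{|G|}\ne1$. We claim that this map identifies the generalized $\lambda$-eigenspaces in $\cW$ and in $H^0(Z_\Lambda,\Omega^1)_\psi$.

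If $\omega/\mathfrak g$ is holomorphic, then $\omega$ pulls back to a form regular at finite points. As $Z\to Y$ is tame, $\omega\in\cW$. Conversely, let $\omega\in\cW$ lie in the generalized eigenspace. The poles of $\omega/\mathfrak g$ lie above $P$ and $\infty$, and they are simple by \eqref{eq:poles}, since $\lambda\ne0$. The residues above $P$ vanish because $(\F_q[t]/P)^\times$ fixes those points and $\psi\ne1$. The residues above $\infty$ vanish because $F^{|G|}$ fixes those points and $\lambda^{|G|}\ne1$. This proves the claim.

Let $M$ be the $\psi$-component of $\big(\varprojlim J[p^j](\Lambda)\big)\otimes_{\Z_p}\cO$. It is a direct summand, as $p\nmid N$. By Lemma~\ref{lem:serre}, the claim and Hensel's lemma, each good $\lambda$ with $\lambda^{|G|}\ne1$ gives a summand of $M$ on which Frobenius has separating reduction. On this summand the generalized eigenspaces of Frobenius are irreducible representations of $G$. We obtain a set $\mathcal Z$ of distinct eigenvalues $\alpha$, with eigenspaces $\rho_\alpha$, such that
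\begin{equation}\label{eq:many}
\sum_{\alpha\in\mathcal Z}\dim\rho_\alpha\ge|G|h.
\end{equation}

Let $\ell\ne p$ be a prime, and fix embeddings of $\overline\Q$ in the coefficient fields. Let $P_\rho(X)$ be the characteristic polynomial of Frobenius on $\Hom_\Gamma(\rho\otimes\psi,V_\ell J\otimes\overline\Q_\ell)$. By Weil's theorem, the reciprocal polynomial of $\prod_\rho P_\rho$ is $\Phi(u,\psi^{\pm1})$. The sign depends on conventions and is immaterial by Lemma~\ref{lem:conj}. The algebra $\End(J)\otimes\overline\Q$ acts faithfully on $V_\ell J\otimes\overline\Q_\ell$. So in this algebra $P_\rho(\mathrm{Frob})$ kills the central idempotent of $\rho\otimes\psi$. Applying this to $M$ gives $P_{\rho_\alpha}(\alpha)=0$ for every $\alpha\in\mathcal Z$.

Now $\sum_\rho\dim\rho\cdot\deg P_\rho=|G|n+O(1)$. Remove one copy of each $\alpha\in\mathcal Z$ from the roots of $P_{\rho_\alpha}$. By \eqref{eq:many}, at most $|G|(n-h)+O(1)$ roots of $\prod_\rho P_\rho$ remain. Since the $\alpha$ are distinct, a root of multiplicity $\mu\ge2$ leaves at least $\mu-1\ge\mu/2$ copies. The proposition follows.
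\end{proof}

\section{The Generic Twist}\label{sec:generic}

The next proposition is the main step. It is essential that $r$ does not depend on $h$.

\begin{proposition}\label{prop:generic}
There are positive integers $r$ and $m$, depending only on $L$, with $p\nmid m$ and the following property. Let $h$ be a sufficiently large multiple of $m$ that is prime to $p$. Let $y_1,\dots,y_r,z$ be indeterminates, and put
\[
g_{y,z}:=\prod_{c=1}^r(y_c-t)\prod_{j=0}^{h-1}(z^{q^j}-t)^{q-1}.
\]
Then $T_{g_{y,z}}$ has at least $|G|h$ good eigenvalues.
\end{proposition}

We first construct some eigenvectors of $\cC$. By F.~K.~Schmidt's theorem, $Y$ has a divisor $\Delta$ of degree $1$ over $\F_q$. Let $\Sigma$ be the product of the monic primes of $\F_q[t]$ lying below its support. By \eqref{eq:gauge}, $\cC$ has only finitely many eigenvalues on $\Sigma^{-1}\cW$. Fix $\zeta\in\Lambda\setminus\{0,1\}$ that is not one of them. Let $m$ be its order, and put $L'=L\F_{q^m}$.

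Call $\pi\in L'$ a \emph{prime function of degree $h$} if
\[
\dv\pi=\mathfrak Q-(h/m)\Delta,
\]
where $\mathfrak Q$ is a place of $L'$ above a monic prime $Q\nmid\Sigma$ of degree $h$ that splits completely in $L'$. Such functions exist for every large multiple $h$ of $m$, and they can be chosen in any fixed invertible residue class to a fixed modulus prime to $\Delta$. Indeed, let $f$ represent the class. By the prime number theorem for ray classes, the ray class of $(h/m)\Delta+\dv f$ contains $\gg q^h/h$ places. Only $O(q^{h/2})$ of them fail to lie over a completely split prime.

Let $\eta\in Y(\Lambda)$ be a point of $\mathfrak Q$. The points above $Q$ are the $|G|h$ distinct points $\sigma F^j\eta$, with $\sigma\in G$ and $j$ modulo $h$. Define
\[
\omega_\pi:=\sum_{i=0}^{m-1}\zeta^{-i}\frac{d\pi^{(i)}}{\pi^{(i)}}\in(\Sigma Q)^{-1}\cW.
\]
By \eqref{eq:cartier}, $\cC\omega_\pi=\zeta\omega_\pi$. The form $\omega_\pi$ has residue $\zeta^{-j}$ at $F^j\eta$, and it is regular at $\sigma F^j\eta$ for $\sigma\ne1$. If $p\nmid h$, define also, for any meromorphic $\omega$,
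\[
\pr_\pi(\omega):=\frac1h\sum_{\sigma\in G}\sum_{j=0}^{h-1}\zeta^j\res_{\sigma F^j\eta}(\omega)\,\sigma\in\Lambda[G].
\]
This map is $G$-linear, and it satisfies $\pr_\pi\cC=\zeta\pr_\pi$ and $\pr_\pi(\omega_\pi)=1$.

We shall use two prime functions $\pi_0$ and $\pi_1$. For $b=0,1$ we write $Q_b$, $\eta_b$, $\omega_b$, $\pr_b$ for the associated objects, and put $\xi_b=t(\eta_b)$. Fix $\pi_1$ once and for all, of degree $h_1>(m+1)|G|$ prime to $p$, and set
\[
r:=(q-1)\deg(\Sigma Q_1).
\]

\begin{lemma}\label{lem:auxiliary}
For every large multiple $h$ of $m$ that is prime to $p$, there is a prime function $\pi_0$ of degree $h$ with the following properties.
\begin{enumerate}
\item[(a)] The element $\sum_\sigma(\omega_1/dt)(\sigma\eta_0)\,\sigma$ is a unit of $\Lambda[G]$.
\item[(b)] For every $C\in\Lambda[G]$ there is $\gamma\in Q_1^{-1}\Lambda[t]$, vanishing at $\infty$, such that
\[
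\pr_0(\gamma\omega_0)=1,\qquad\pr_1(\gamma\omega_0)=C,\qquad\pr_0(\gamma\omega_1)=\pr_1(\gamma\omega_1)=0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The determinant of $\sum_\sigma(\omega_1/dt)(\sigma\eta)\,\sigma$ in the regular representation is a rational function of $\eta$. At $\eta=\eta_1$ the diagonal entries have a pole and the others are regular, so this function is not identically zero. Hence it is nonzero at every point of large degree, and (a) holds for any $\pi_0$ of large degree.

(b) To $(b_0,\dots,b_{h_1-1})\in\Lambda^{h_1}$ attach
\[
\gamma=\sum_j\frac{b_j}{t-\xi_1^{q^j}},\qquad\beta(w)=\sum_jb_jw^{q^j}.
\]
Choose $a\in K^\times$ whose divisor agrees with $t_*\Delta$ at the finite places. The linear conditions
\[
\pr_1(\gamma\omega_1)=0,\qquad\beta\big((a'/a)(\xi_1)\big)=0
\]
define a subspace $V\subset\Lambda^{h_1}$ of dimension at least $h_1-|G|-1\ge m|G|$. A nonzero $\beta$ has degree less than $q^{h_1}$, so it cannot vanish on all of $\F_{q^{h_1}}$. We can therefore choose $w_{\sigma,i}\in\F_{q^{h_1}}$, for $\sigma\in G$ and $0\le i<m$, such that the $m|G|$ linear forms $\beta(w_{\sigma,i})$ are independent on $V$. These choices do not depend on $h$.

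Write $f_i=d\pi_0^{(i)}/(\pi_0^{(i)}dt)$, with $i$ taken modulo $m$, so that $f_{i+1}(F\eta)=f_i(\eta)^q$. The points $\sigma F^{-i}\eta_1$ with $0\le i<m$ lie on the $m|G|$ distinct places of $L'$ above $Q_1$, each of which has residue field $\F_{q^{h_1}}$. If $\pi_0\equiv1+cQ_1\pmod{Q_1^2}$, then $f_0\equiv cQ_1'\pmod{Q_1}$. By the Chinese remainder theorem, a fixed congruence of this form ensures that
\[
f_i(\sigma\eta_1)=w_{\sigma,i}\qquad\text{for all }\sigma\text{ and }i.
\]
Choose $\pi_0$ of degree $h>h_1$ satisfying this congruence.

Take $(b_j)\in V$. Since $\gamma\omega_1$ is regular above $Q_0$, we have $\pr_0(\gamma\omega_1)=0$. The norm $\prod_{\sigma,i}\sigma\pi_0^{(i)}$ is a constant multiple of $Q_0a^{-h}$. Its logarithmic derivative at $\eta_1$ gives
\[
(Q_0'/Q_0)(\xi_1)=h\,(a'/a)(\xi_1)+\sum_{\sigma,i}w_{\sigma,i}.
\]
Consequently
\begin{align*}
\pr_0(\gamma\omega_0)&=\frac1h\sum_{j=0}^{h-1}\gamma(\xi_0^{q^j})=-\frac1h\,\beta\big((Q_0'/Q_0)(\xi_1)\big)=-\frac1h\sum_{\sigma,i}\beta(w_{\sigma,i}),\\
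\pr_1(\gamma\omega_0)&=\frac1{h_1}\sum_{\sigma,i,j}\zeta^{j-i}b_jf_i(\sigma F^j\eta_1)\,\sigma=\frac1{h_1}\sum_{\sigma,i}\zeta^{-i}\beta(w_{\sigma,i})\,\sigma.
\end{align*}
Because $\zeta\ne1$, these are $1+|G|$ independent linear forms in the numbers $\beta(w_{\sigma,i})$. So they take every possible value on $V$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
Take $\pi_0$ from Lemma~\ref{lem:auxiliary}, and put $\Pi=\Sigma Q_0Q_1$. Define the $G$-linear map
\[
\ev(\omega):=\sum_\sigma\res_{\sigma\eta_0}\Big(\frac\omega{t-\xi_0}\Big)\,\sigma.
\]
By Lemma~\ref{lem:auxiliary}(a), $\ev(\omega_1)$ is a unit. So $\ev(\omega_0+C\omega_1)=\ev(\omega_0)+C\ev(\omega_1)$ runs through all of $\Lambda[G]$ as $C$ does. Every endomorphism of the module $\Lambda[G]$ is a right multiplication. We may therefore choose $C$ such that
\begin{equation}\label{eq:choice}
\text{right multiplication by }\ev(\omega_0+C\omega_1)\text{ is separating on }\Lambda[G].
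\end{equation}
Let $\gamma$ be as in Lemma~\ref{lem:auxiliary}(b).

\smallskip
\emph{Step 1: moving the eigenvector.} The residues above $Q_0Q_1$ identify $\Pi^{-1}\cW/\Sigma^{-1}\cW$ with a permutation module. On it $\cC$ acts by $|G|$ cycles of length $h$ and $|G|$ cycles of length $h_1$. These lengths are prime to $p$, and $\zeta$ is not an eigenvalue on $\Sigma^{-1}\cW$. So the generalized $\zeta$-eigenspace of $\cC$ on $\Pi^{-1}\cW$ is $\Lambda[G]\omega_0\oplus\Lambda[G]\omega_1$, and the spectral projection is given by $(\pr_0,\pr_1)$.

On $\Pi^{-1}\cW\otimes\Lambda[[s]]$, consider
\[
T\omega:=\cC\big((1+s\gamma)\omega\big).
\]
By \eqref{eq:gauge}, this is conjugate to $T_g$ for the polynomial $g=\Pi^{q-1}(1+s\gamma)$. Apply Lemma~\ref{lem:perturb}(b). On the summand belonging to $\zeta$, the operator $(T-\zeta)/s$ reduces to
\[
\omega_0\mapsto\zeta(\omega_0+C\omega_1),\qquad\omega_1\mapsto0.
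\]
This reduction is $\zeta$ on $\Lambda[G](\omega_0+C\omega_1)$ and $0$ on $\Lambda[G]\omega_1$. By Hensel's lemma there is a $T$-stable summand $E$, free of rank one over $\Lambda[[s]][G]$, that reduces to $\Lambda[G](\omega_0+C\omega_1)$. No eigenvalue of $T$ on $E$ occurs on the complementary summand.

Put $a_j=1+s\gamma(\xi_0^{q^j})$. By \eqref{eq:cartier},
\begin{equation}\label{eq:shift}
\res_{\sigma F^{j+1}\eta_0}(T\omega)=a_j\res_{\sigma F^j\eta_0}(\omega)
\end{equation}
whenever $\omega$ has at most a simple pole at $\sigma F^j\eta_0$. Taking residues above $Q_0$ is injective on $E$, since it is injective modulo $s$. Hence $T^h=a_0\dotsm a_{h-1}$ on $E$. As $p\nmid h$ and $T\equiv\zeta$ on $E$ modulo $s$, it follows that $T$ acts on $E$ as a scalar $\lambda\in\Lambda[[s]]$, with
\begin{equation}\label{eq:lambda}
\lambda^h=a_0\dotsm a_{h-1}.
\end{equation}
Let $\omega^*$ be the generator of $E$ with $\sum_\sigma\res_{\sigma\eta_0}(\omega^*)\,\sigma=1$. It reduces to $\omega_0+C\omega_1$. By \eqref{eq:shift}, it is regular at $\sigma F^j\eta_0$ for all $\sigma\ne1$ and all $j$.

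Let $\Bbbk$ be an algebraic closure of $\Lambda((s))$. The generalized $\lambda$-eigenspace of $T$ is $\Bbbk[G]\omega^*$. Define $c_j$, for $j$ modulo $h$, by $c_0=1/h$ and $a_jc_{j+1}=\lambda c_j$; this is consistent by \eqref{eq:lambda}. Put
\[
\pr^*(\omega):=\sum_\sigma\sum_{j=0}^{h-1}c_j\res_{\sigma F^j\eta_0}(\omega)\,\sigma.
\]
By \eqref{eq:shift}, $\pr^*T=\lambda\pr^*$ on $\Pi^{-1}\cW\otimes\Bbbk$, and $\pr^*(\omega^*)=1$. So $\omega\mapsto\pr^*(\omega)\omega^*$ is the spectral projection for $\lambda$.

\smallskip
\emph{Step 2: splitting the eigenspace.} The polynomial $(\Sigma Q_1)^{q-1}(1+s\gamma)$ is monic of degree $r$, and $(-1)^{q-1}=1$ in $\F_q$. So it equals $\prod_c(y_c^*-t)$ for some $y^*\in\Bbbk^r$. Put $z=\xi_0+\varepsilon$, where $\varepsilon$ is a new parameter. For $j\ge1$ we have $z^{q^j}\equiv\xi_0^{q^j}\pmod{\varepsilon^2}$, and therefore
\[
g_{y^*,\,\xi_0+\varepsilon}\equiv\Pi^{q-1}(1+s\gamma)\Big(1+\frac\varepsilon{t-\xi_0}\Big)\pmod{\varepsilon^2}.
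\]
After the conjugation \eqref{eq:gauge}, the corresponding operator is
\[
\omega\longmapsto T\omega+\varepsilon\,T\Big(\frac\omega{t-\xi_0}\Big)+O(\varepsilon^2).
\]
Let $\sigma\ne1$. The form $\omega^*/(t-\xi_0)$ has at most a simple pole at $\sigma\eta_0$, and it is regular at $\sigma F^j\eta_0$ for $0<j<h$. Hence \eqref{eq:shift} gives
\[
\pr^*T\Big(\frac{\omega^*}{t-\xi_0}\Big)\in\frac\lambda h\ev(\omega^*)+\Bbbk\cdot1.
\]
Right multiplication by $\ev(\omega^*)$ is separating, because by \eqref{eq:choice} it is separating modulo $s$. This property is unaffected by scaling and by adding scalars. By Lemma~\ref{lem:perturb}(b), every eigenvalue at $(y^*,\xi_0+\varepsilon)$ that reduces to $\lambda$ at $\varepsilon=0$ is good.

\smallskip
\emph{Step 3: from one eigenvalue to $h$ of them.} Write the characteristic polynomial of $T_{g_{y,z}}$ on $W_{h+r}$ as $\cA(X,y,z)\,\cB(X,y,z)$. Here the roots of $\cB$ are the good eigenvalues and the roots of $\cA$ are the others. By Lemma~\ref{lem:specialize}(a) and Step~2, no root of $\cA(X,y^*,\xi_0+\varepsilon)$ reduces to $\lambda$. Thus
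\begin{equation}\label{eq:nonzero}
\cA(\lambda,y^*,\xi_0)\ne0.
\end{equation}

Now set $z=\xi_0$ and keep $y$ generic. By \eqref{eq:gauge}, the operator is conjugate to $\omega\mapsto\cC\big(\prod_c(y_c-t)\,\omega\big)$ on $Q_0^{-1}\cW$. On the quotient $Q_0^{-1}\cW/\cW$ it acts by $|G|$ weighted cycles of length $h$, with characteristic polynomial $\Psi^{|G|}$, where
\[
\Psi(X,y):=X^h-Q_0(y_1)\dotsm Q_0(y_r).
\]
So $\Psi^{|G|}$ divides $\cA(X,y,\xi_0)\,\cB(X,y,\xi_0)$. The polynomial $\Psi$ is irreducible, by Eisenstein's criterion at $y_1-\xi_0$. Since $\prod_j(\Sigma Q_1)(\xi_0^{q^j})$ lies in $\F_q^\times$, we have $\prod_cQ_0(y^*_c)=a_0\dotsm a_{h-1}$. Hence $\Psi(\lambda,y^*)=0$ by \eqref{eq:lambda}. By \eqref{eq:nonzero}, $\Psi$ does not divide $\cA(X,y,\xi_0)$. Therefore $\Psi^{|G|}$ divides $\cB(X,y,\xi_0)$, and $\deg_X\cB\ge|G|h$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:orders}}\label{sec:proofs}

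To reach characters of every order, we use a bound for Jacobsthal's function.

\begin{lemma}[Iwaniec \cite{Iwaniec}]\label{lem:iwaniec}
There is an absolute constant $c$ such that, for every $M\ge1$, any run of at least $c\log^2(2M)$ consecutive integers contains an integer prime to $M$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large in terms of $L$ and $B$. Put $N=q^n-1$ and $d=\dim W_n=|G|n+O(1)$. Fix a proper divisor $e$ of $N$, and let $w$ be the least integer with
\[
q^w\ge(en)^{B+5}.
\]
Then $q^w>5d^4$. Let $r$ and $m$ be as in Proposition~\ref{prop:generic}. Let $h$ be the largest multiple of $m$ that is prime to $p$ and at most $n-(r+4)w$. Then
\[
n-h\le(r+4)w+2m\ll_{L,B}\log(en).
\]
If $h$ is too small for Proposition~\ref{prop:generic}, then $n\ll_{L,B}\log(en)$, and the trivial bound $\cE(\chi)\ll n$ suffices for this $e$. So assume that the proposition applies.

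By Lemma~\ref{lem:iwaniec} with $M=N/e$, there is an integer $1\le k'<q^w$ such that
\[
k:=k'+\sum_{c=1}^rq^{(c+1)w}+q^{(r+2)w}(q^h-1)
\]
is $e$ times an integer prime to $N/e$. Thus $\gcd(k,N)=e$. Let $k'=\sum_{i<w}\kappa_iq^i$ be the expansion in base $q$. Introduce one more indeterminate $x$, and put
\[
g:=g_{y,z}\prod_{i<w}(x^{q^i}-t)^{\kappa_i}.
\]
Since $\deg g\le(q-1)n$, the operator $T_g$ acts on $W_n$. Its entries have degree less than $q^w$ in $x$, at most $1$ in each $y_c$, and less than $q^h$ in $z$.

The operator $x^{-k'}T_g$ is a polynomial in $1/x$ with constant term $T_{g_{y,z}}$. By Proposition~\ref{prop:generic} and Lemma~\ref{lem:perturb}(a), it has at least $|G|h$ good eigenvalues that are units at $x=\infty$. As $k'\ge1$, the operator $T_g$ has at least $|G|h$ good eigenvalues outside $\Lambda$. Apply Lemma~\ref{lem:specialize}(b) to the factor $\cB$ formed by all its good eigenvalues outside $\Lambda$. We obtain a nonzero $D\in\Lambda[x,y,z]$ with
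\[
\deg_xD<q^{2w},\qquad\deg_{y_c}D<q^w,\qquad\deg_zD<q^{w+h}.
\]

Now substitute
\begin{equation}\label{eq:subst}
x=\theta,\qquad y_c=\theta^{q^{(c+1)w}},\qquad z=\theta^{q^{(r+2)w}}.
\end{equation}
By the degree bounds, distinct monomials of $D$ become distinct powers of $\theta$. So $D$ becomes a nonzero polynomial in $\theta$ of degree less than $q^{(r+3)w+h}\le q^{n-w}$. This polynomial depends on $n$ and $e$ but not on any prime $P$. Discard the at most $q^{n-w}$ primes of degree $n$ that share a root with it.

Let $\theta$ be a root of one of the remaining primes $P$. Under \eqref{eq:subst}, $g$ takes the form required in Proposition~\ref{prop:lift}, with exponent $k$. By the choice of $D$, the operator $T_g$ then has at least $|G|h$ good eigenvalues $\lambda$ with $\lambda^{|G|}\ne1$. Hence every $\chi$ modulo $P$ with $e(\chi)=e$ satisfies
\[
\cE(\chi)\le2|G|(n-h)+O(1)\ll_{L,B}\log(en).
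\]
As $e$ varies, the number of discarded primes is at most $\sum_{e\ge1}q^n(en)^{-B-5}\ll q^n/n^B$. This proves the first assertion.

For the average, take $B=2$. There are $\gg q^n/n$ primes of degree $n$, and $\cE(\chi)\ll n$ always, so the discarded primes contribute $O(1)$. For each prime $P$ we have
\[
\frac1N\sum_{\chi\bmod P}\log e(\chi)=\frac1N\sum_{k\bmod N}\log\gcd(k,N)=\sum_{\ell^j\mid N}\frac{\log\ell}{\ell^j},
\]
where $\ell^j$ runs over prime powers. The terms with $\ell^j\le\log N$ contribute $O(\log\log N)=O(\log n)$. The other terms contribute at most $1$, since $\sum_{\ell^j\mid N}\log\ell=\log N$. The second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orders} and Corollary~\ref{cor:poles}]
For each $\rho$, the number of zeros of $L(u,\rho\otimes\chi)$ that are simple zeros of $\Phi(u,\chi)$ is $n\dim\rho+O(1+\cE(\chi))$. At such a point, $\zeta_{L^H}(u,\chi)$ has order exactly $\dim\rho^H$, and $L(u,\xi\otimes\chi)$ has order exactly $a_\rho$. All other points together account for $O(\cE(\chi))$ zeros and poles of these functions, counted with multiplicity. Now average over $\cF_n$ and apply Theorem~\ref{thm:main}.
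\end{proof}

\section{Conclusion and conjectures}\label{sec:conclusion}

Over $\F_q(t)$, the Artin factorization thus accounts for the order of almost every zero of a twisted Dedekind zeta function. Our argument uses Galois conjugation and reduction modulo $p$ of the zeros themselves, and we see no analogue of either over number fields. Two natural statements also remain open over function fields.

\begin{conjecture}
As $n\to\infty$, the proportion of $\chi\in\cF_n$ with $\cE(\chi)=0$ tends to $1$.
\end{conjecture}

The Cartier operator detects an inverse zero only at primes above $p$ where it is a unit. In particular it says nothing about the central point $u=q^{-1/2}$. So this conjecture needs more than a sharper choice of the parameters in Section~\ref{sec:proofs}.

\begin{conjecture}
For almost all primes $P$ of degree $n$, all but a proportion $o(1)$ of the zeros of $\prod_{\chi\ne1}\Phi(u,\chi)$ are simple, where the product runs over the characters modulo $P$.
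\end{conjecture}

This would give the exact order of almost every zero of the Dedekind zeta function of $LK_P$. Theorem~\ref{thm:main} controls coincidences between factors with the same character $\chi$, and it remains to control those between different characters.

\end{document}
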